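\documentclass[12pt,reqno]{amsart}

\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^1}
\newcommand{\D}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\weak}{\rightharpoonup}
\newcommand{\weakstar}{\stackrel{*}{\rightharpoonup}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}

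\title[Finite-energy solutions in two dimensions]{Global finite-energy weak solutions to the Navier--Stokes--Maxwell system in 2D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the barotropic Navier--Stokes--Maxwell system on the two-dimensional torus, with displacement current and Ohm's law, has a global weak solution for every $\gamma>1$ and all data of finite energy. Vacuum is permitted, and the initial fields are only square integrable. We also obtain global weak solutions of the incompressible system on $\R^2$ and $\T^2$ for arbitrary $L^2$ data, which settles the planar case of the existence problem in the energy space. In both settings the class of finite-energy solutions is sequentially stable.

For a prescribed velocity in $L^2_tH^1_x$, the planar Maxwell--Ohm system is known to create Lorentz-force defects along light rays. We show that the magnetic field is nevertheless compact outside a family of rays of small logarithmic capacity. The momentum equation cannot sustain a force on such a family, and so the Lorentz force passes to the limit.
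\end{abstract}

\maketitle

\section{Introduction}

In the Navier--Stokes--Maxwell system a viscous conducting fluid is driven by the Lorentz force, while the electromagnetic field is driven by the current that Ohm's law assigns to the moving fluid. When the displacement current is retained, the field obeys a hyperbolic equation and gains no regularity from the dissipation. The energy bounds the current $j$ and the magnetic field $B$ in $L^2$, so along a sequence of approximate solutions both factors of $j\times B$ are known to converge only weakly. This has prevented the construction of Leray-type solutions in more than one dimension.

For the incompressible system in the plane, Masmoudi~\cite{Masmoudi} proved global well-posedness when the initial fields lie in $H^s$, $0<s<1$. Ars\'enio and Gallagher~\cite{AG} obtained bounds in this class that are uniform in the speed of light. Ibrahim and Keraani~\cite{IK} and Germain, Ibrahim and Masmoudi~\cite{GIM} replaced $H^s$ by a logarithmic refinement of $L^2$ for small data, and Ars\'enio, Houamed and Said-Houari~\cite{AHS} treated inhomogeneous fluids. The existence of weak solutions for arbitrary $L^2$ data is discussed in \cite{Masmoudi,ASR} and is recorded as open in the recent papers \cite{HIS,SH}.

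The closest results to ours are two papers of Yu. In \cite{Yu1} he constructs global finite-energy weak solutions of the compressible system in one dimension, for every $\gamma>1$. The proof rests on the fact that, in one dimension, weak convergence of the velocity in $L^2_tH^1_x$ and strong convergence of the initial fields force strong convergence of the fields. In \cite{Yu2} he shows that this principle is false in two dimensions. There are velocities tending to zero in $L^2_tH^1_x$ and initial fields tending to zero in $L^2$ for which the currents stay bounded and the Lorentz forces converge to a nonzero measure on a light ray.

Here we extend the existence theorem of \cite{Yu1} to two dimensions, with the same range of $\gamma$ and the same class of data, and we prove its incompressible counterpart. By the example of \cite{Yu2}, the Maxwell--Ohm equations alone cannot identify the Lorentz force. We use them to locate the possible defect, and the momentum equation to remove it.

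Let $\Omega$ be $\T^2=\R^2/\mathbb Z^2$ or $\R^2$. The fields $u,E,B,j$ take values in $\R^3$ and depend on $(t,x)\in(0,\infty)\times\Omega$. We put $\nabla=(\partial_1,\partial_2,0)$ and regard planar vectors as elements of $\R^3$. Let $a,\mu,\eps,\sigma>0$, $\mu+\lambda\ge0$ and $\gamma>1$. The compressible system, posed on $\T^2$, is
\begin{gather}
 \rho_t+\diver(\rho u)=0,\label{eq:mass}\\
 (\rho u)_t+\diver(\rho u\otimes u)+a\nabla\rho^\gamma
   -\mu\Delta u-(\mu+\lambda)\nabla\diver u=j\times B,\label{eq:mom}\\
 \eps E_t-\curl B=-j,\qquad B_t+\curl E=0,\qquad \diver B=0,\label{eq:maxwell}\\
 j=\sigma(E+u\times B).\label{eq:ohm}
\end{gather}
In the incompressible system, \eqref{eq:mass}--\eqref{eq:mom} are replaced by
\begin{equation}
 u_t+\diver(u\otimes u)+\nabla\pi-\mu\Delta u=j\times B,\qquad \diver u=0.
 \label{eq:inc}
\end{equation}
Replacing $(t,\rho,u,E)$ by $(t/\sqrt\eps,\rho/\eps,\sqrt\eps\,u,\sqrt\eps\,E)$ only multiplies the other coefficients by positive constants. We therefore take $\eps=1$ throughout, and write $X=(E,B)$.

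Since $(j\times B)\cdot u-j\cdot E=-|j|^2/\sigma$, the energy
\[
 \mathcal E(t)=\int_{\T^2}\Bigl(\frac12\rho|u|^2+\frac{a}{\gamma-1}\rho^\gamma+\frac12|X|^2\Bigr)dx
\]
of a smooth solution of \eqref{eq:mass}--\eqref{eq:ohm} satisfies
\begin{equation}
 \mathcal E(t)+\int_0^t\!\!\int\Bigl(\mu|\nabla u|^2+(\mu+\lambda)(\diver u)^2+\frac1\sigma|j|^2\Bigr)\,dx\,ds\le\mathcal E_0,
 \label{eq:energy}
\end{equation}
in fact with equality. In the incompressible case the same holds with $\mathcal E=\frac12\|u\|_2^2+\frac12\|X\|_2^2$.

\subsection{Maxwell--Ohm compactness away from exceptional rays}

We call $(v,X)$ a \emph{Maxwell--Ohm solution of size $A$} on $[0,T]$ if $X\in C([0,T];L^2(\Omega))$ solves \eqref{eq:maxwell} in distributions with $j=\sigma(E+v\times B)$, and
\[
 \|v\|_{L^2_tH^1_x}+\|X\|_{L^\infty_tL^2_x}+\|j\|_{L^2_{t,x}}\le A.
\]
A \emph{ray} is a path $\ell(t)=y+t\omega$ with $(y,\omega)\in\Omega\times\Sp$. On the torus, $|z|$ denotes the distance from $z$ to the origin. Fix a radial function $\zeta\in C_c^\infty(\{|z|<1/4\})$ with $0\le\zeta\le1$ and $\zeta=1$ for $|z|\le1/8$. For $0\le\tau\le1/2$ set
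\[
 k_\tau(z)=\zeta(z)\log\frac1{\sqrt{|z|^2+\tau^2}},\qquad
 w_\tau(z)=\frac{\one_{\{|z|<1/4\}}}{|z|+\tau}.
\]
To a compactly supported measure $\nu\ge0$ on the rays, of total mass $\|\nu\|$, we attach the potentials
\[
 \chi_{\nu,\tau}(t,x)=\int k_\tau(x-\ell(t))\,d\nu(\ell),\qquad
 W_{\nu,\tau}(t,x)=\int w_\tau(x-\ell(t))\,d\nu(\ell).
\]
The function $W_{\nu,\tau}$ dominates $\chi_{\nu,\tau}$ and its space-time gradient. When it is small in $L^2$, the set $\{\chi_{\nu,\tau}\ge1\}$ therefore has small capacity. Below, $P_N$ and $S_N$ are the Littlewood--Paley projections fixed in Section~\ref{sec:removal}.

\begin{theorem}[Compactness away from exceptional rays]\label{thm:maxwell}
There are constants $C,L_0$, depending only on $A,T,\sigma$, such that every Maxwell--Ohm solution of size $A$, with initial value $X_0$, has the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
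\item For every dyadic $N\ge2$,
\[
 \|P_NB\|_{L^\infty_tL^2_x}\le Ce^{C\sqrt{\log N}}\bigl(\|\one_{\{|D|\ge N/2\}}X_0\|_2+N^{-1/32}\bigr).
\]
\item For every $L\ge L_0$ and every dyadic $N_0$, there are $\tau\in(0,1/4]$ and a compactly supported measure $\nu\ge0$ on the rays such that
\begin{equation}
 \|\nu\|+\|W_{\nu,\tau}\|_{L^2_{t,x}}^2\le CL^{-2}
 \label{eq:small}
\end{equation}
and, for all $t\in[0,T]$,
\begin{equation}
 \|(B-S_{N_0}B)(t)\|_{L^2(\{\chi_{\nu,\tau}(t,\cdot)<1\})}
 \le Ce^{\sigma L}\bigl(\|\one_{\{|D|\ge N_0\}}X_0\|_2+N_0^{-1/32}\bigr).
 \label{eq:quasi}
\end{equation}
\end{enumerate}
\end{theorem}

Part (i) gives strong compactness of $B$ when the initial fields have some positive regularity. Part (ii) is the statement at the energy level, and the example of \cite{Yu2} shows that its exceptional set cannot be omitted.

The proof uses the Strichartz estimate~\cite{Strichartz} to discard the velocity frequencies above $N^{7/8}$ in the equation for $P_NX$. A wave packet transform, in the spirit of C\'ordoba and Fefferman~\cite{CF}, then yields a transport inequality along rays. We assume no time regularity of $v$, since none is available on the vacuum set. Waves can therefore be reflected, and the inequality couples opposite directions. A ray is exceptional if a maximal function of $v$ has a large integral along it. The bound for this maximal function is modeled on the theory of tangential limits in the Dirichlet space \cite{NRS,Twomey}. The comparison of capacities at different times follows Kaufman's potential-theoretic treatment of projections~\cite{Kaufman}. Part (i) is a losing estimate of the kind described in \cite[Chapter~3]{BCD}.

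\subsection{The global finite-energy existence results}

To pass from Theorem~\ref{thm:maxwell} to existence, we test the momentum equation with a truncation of $\chi_{\nu,\tau}$. This shows that the force acting on the exceptional set is small. The step is a form of concentration-cancellation in the sense of DiPerna and Majda~\cite{DM}. Cutting off test functions along a moving point is also familiar from small-body limits; see \cite{FRZ}.

When $\gamma$ is close to one, the pressure and the convective term are barely integrable, and smallness of $W_{\nu,\tau}$ in $L^2$ does not control them. For the pressure we use a moving version of the test function $(x-y)/|x-y|$, which underlies the weighted estimates of Frehse, Steinhauer and Weigant~\cite{FSW} and is related to the estimates of Plotnikov and Weigant~\cite{PW}. For the convective term we use the continuity equation to show that the mass near a ray varies slowly outside a small set of times.

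Once the Lorentz force is identified, the construction follows the theory of Lions~\cite{Lions} and Feireisl, Novotn\'y and Petzeltov\'a~\cite{FNP,Feireisl}. As in \cite{Yu1}, the Maxwell--Ohm equations are solved exactly at every level of approximation.

\subsection{Finite-energy formulation and main existence theorems}

Let $p_0=2\gamma/(\gamma+1)$. Data $(\rho_0,m_0,E_0,B_0)$ on $\T^2$ have \emph{finite energy} if
\begin{gather*}
 0\le\rho_0\in L^\gamma,\qquad \int\rho_0\,dx>0,\qquad
 X_0=(E_0,B_0)\in L^2,\qquad \diver B_0=0,\\
 m_0=0\ \text{a.e. on }\{\rho_0=0\},\qquad |m_0|^2/\rho_0\in L^1.
\end{gather*}
Their energy $\mathcal E_0$ is computed with $|m_0|^2/\rho_0$, set to zero on the vacuum, in place of $\rho|u|^2$.

\begin{definition}[Finite-energy weak solution]\label{def:weak}
A finite-energy weak solution of \eqref{eq:mass}--\eqref{eq:ohm} on $(0,T)$ consists of functions
\begin{gather*}
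 0\le\rho\in C_w([0,T];L^\gamma),\qquad u\in L^2_tH^1_x,\qquad \rho u\in C_w([0,T];L^{p_0}),\\
 X\in C([0,T];L^2),\qquad j\in L^2_{t,x},
\end{gather*}
with $(\rho,\rho u,X)|_{t=0}=(\rho_0,m_0,X_0)$, that satisfy \eqref{eq:mass}--\eqref{eq:maxwell} in distributions, \eqref{eq:ohm} almost everywhere, and \eqref{eq:energy} for almost every $t$. We also require
\begin{equation}
 \partial_tb(\rho)+\diver(b(\rho)u)+(\rho b'(\rho)-b(\rho))\diver u=0
 \label{eq:renorm}
\end{equation}
in distributions whenever $b\in C^1([0,\infty))$ and $b'$ has compact support.

For the incompressible system the conditions on the fluid become $u\in C_w([0,T];L^2)\cap L^2_tH^1_x$, $u(0)=u_0$ and $\diver u=0$, and \eqref{eq:inc} is tested with smooth, compactly supported, divergence-free fields. A solution is global if it is a solution on every $(0,T)$.
\end{definition}

\begin{theorem}[Compressible flow with vacuum]\label{thm:main}
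Let $\gamma>1$. For all finite-energy data on $\T^2$, system \eqref{eq:mass}--\eqref{eq:ohm} has a global finite-energy weak solution.

Moreover, consider any sequence of finite-energy weak solutions on $(0,T)$ whose data converge to finite-energy data in the sense that
\[
 \rho_{0,n}\to\rho_0\text{ in }L^\gamma,\quad m_{0,n}\weak m_0\text{ in }L^{p_0},\quad
 X_{0,n}\to X_0\text{ in }L^2,\quad \mathcal E_{0,n}\to\mathcal E_0.
\]
Then a subsequence converges weakly to a finite-energy weak solution with the limiting data, and $j_n\times B_n\to j\times B$ in distributions.
\end{theorem}

\begin{theorem}[Incompressible flow]\label{thm:inc}
Let $\Omega$ be $\R^2$ or $\T^2$, and let $u_0,E_0,B_0\in L^2(\Omega)$ with $\diver u_0=\diver B_0=0$. Then system \eqref{eq:maxwell}--\eqref{eq:inc} has a global finite-energy weak solution. The stability assertion of Theorem~\ref{thm:main} holds for data converging in $L^2$.
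\end{theorem}

\begin{remark}[The one-dimensional case]
Consider fields that depend only on $x_1$ and have the form $u=(u_1,0,0)$, $E=(0,0,E_3)$, $B=(0,B_2,0)$. Every approximation and limit in Section~\ref{sec:construction} preserves this class. Theorem~\ref{thm:main} thus contains the existence statement of \cite{Yu1}, with viscosity $2\mu+\lambda$. The further bound $\rho\in L^{\gamma+1}_{t,x}$ proved there comes from a one-dimensional test function, and we do not claim it for general planar data.
\end{remark}

\begin{remark}[What remains open]
We prove neither uniqueness nor energy equality, and the three-dimensional problem remains open. Our argument meets two obstacles there. The Strichartz estimates no longer gain a power of the frequency in Lemma~\ref{lem:transport}. Also, the kernel associated with $H^1$ becomes $|x|^{-1}$, which is not locally integrable on a line, so the analogue of \eqref{eq:kaufman} fails.
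\end{remark}

Section~\ref{sec:removal} shows that a viscous flow cannot carry a force on a small family of rays. Section~\ref{sec:maxwell} proves Theorem~\ref{thm:maxwell}. Section~\ref{sec:construction} combines the two to identify the Lorentz force and constructs the solutions.

\section{Energy consequences and the removal of light rays}\label{sec:removal}

Constants in $\lesssim$ may depend on $A$, $T$, the physical parameters and a fixed test function, but never on frequencies, rays, $\nu$ or $\tau$. We write $\gamma'=\gamma/(\gamma-1)$, and $\langle f\rangle$ for the mean of $f$ over $\T^2$. If $\rho\ge0$, then
\begin{equation}
 \langle\rho\rangle\,|\langle u\rangle|
 \le\langle\rho\rangle^{1/2}\|\sqrt\rho\,u\|_2+\|\rho\|_\gamma\|u-\langle u\rangle\|_{\gamma'}.
 \label{eq:poincare}
\end{equation}
Hence \eqref{eq:energy} and a positive total mass bound $u$ in $L^2_tH^1_x$.

Choose smooth radial functions $\psi_N\ge0$, $N=1,2,4,\dots$, with $\sum\psi_N^2=1$. Here $\psi_1$ is supported in $|\xi|\le2$, and for $N\ge2$ the function $\psi_N(\xi)=\psi(\xi/N)$ is supported in $N/2\le|\xi|\le2N$. Put $P_N=\psi_N(D)^2$ and $S_R=\sum_{N\le R}P_N$ for real $R\ge1$. For $2\le q<\infty$, Bernstein's inequality gives
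\begin{equation}
 \|S_Rf\|_\infty\lesssim\sqrt{\log 2R}\,\|f\|_{H^1},\qquad
 \|P_Nf\|_q\lesssim N^{-2/q}\|f\|_{H^1}.
 \label{eq:bernstein}
\end{equation}
Let $\kappa_\tau(z)=\log(e+(|z|+\tau)^{-1})$. Uniformly in $0<\tau\le1/2$, we have $k_\tau\ge0$ and
\begin{equation}
\begin{gathered}
 k_\tau+|\nabla k_\tau|+|\partial_\tau k_\tau|\lesssim w_\tau,\qquad
 \|w_\tau\|_1+\|\Delta k_\tau\|_1\lesssim1,\\
 w_\tau*w_\tau\lesssim\kappa_\tau\lesssim1+k_\tau.
\end{gathered}
\label{eq:kernels}
\end{equation}

A \emph{forced compressible flow of size $A$} is a quadruple $(\rho,u,p,F)$ on $(0,T)\times\T^2$ such that $\rho\ge0$, $p\ge a\rho^\gamma$,
\[
 \|p\|_{L^\infty_tL^1_x}+\|\sqrt\rho\,u\|_{L^\infty_tL^2_x}+\|u\|_{L^2_tH^1_x}+\|F\|_{L^2_tL^1_x}\le A,
\]
equation \eqref{eq:mass} holds, and
\begin{equation}
\begin{split}
 \iint F\cdot\Psi={}&-\iint\bigl[\rho u\cdot(\partial_t+u\cdot\nabla)\Psi+p\diver\Psi\bigr]\\
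 &+\iint\bigl[\mu\nabla u:\nabla\Psi+(\mu+\lambda)\diver u\diver\Psi\bigr]
\end{split}
\label{eq:forced}
\end{equation}
for all $\Psi\in C_c^\infty((0,T)\times\T^2)$. By mollification, both equations accept Lipschitz test functions with compact support in time.

A \emph{forced incompressible flow of size $A$} is a pair $(u,F)$ on $(0,T)\times\Omega$ with $\diver u=0$ and $\|u\|_{L^\infty_tL^2_x}+\|u\|_{L^2_tH^1_x}+\|F\|_{L^2_tL^1_x}\le A$, which satisfies \eqref{eq:forced} with $\rho=1$ for all divergence-free $\Psi\in C_c^\infty((0,T)\times\Omega)$.

\begin{lemma}[Pressure near rays]\label{lem:pressure}
For a forced compressible flow of size $A$ and $0<\tau\le1/2$,
\[
 \iint p\,W_{\nu,\tau}\lesssim\|\nu\|+\|W_{\nu,\tau}\|_{L^2_{t,x}}.
\]
\end{lemma}

\begin{proof}
Let $\Phi(z)=\zeta(z)z/\sqrt{|z|^2+\tau^2}$. The factor $z/\sqrt{|z|^2+\tau^2}$ is the gradient of a convex function, and its divergence is at least $(|z|+\tau)^{-1}$. Thus
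\[
 |\Phi|\le1,\qquad |D\Phi|\lesssim w_\tau,\qquad
 \xi\cdot D\Phi\,\xi\ge-C|\xi|^2,\qquad \diver\Phi\ge w_\tau-C.
\]
Fix a ray $\ell$ with direction $\omega$, and evaluate $\Phi$ at $x-\ell(t)$. Then $(\partial_t+u\cdot\nabla)\Phi=D\Phi\,(u-\omega)$. Take $\vartheta\in C_c^\infty(0,T)$ with $0\le\vartheta\le1$ and $\|\vartheta'\|_1\le2$. Use $\Psi=\vartheta\Phi$ in \eqref{eq:forced}, test \eqref{eq:mass} with $\omega\cdot\Psi$, and subtract. This gives
\begin{multline*}
 \iint\vartheta\bigl[\rho(u-\omega)\cdot D\Phi\,(u-\omega)+p\diver\Phi\bigr]\\
 \le-\iint\vartheta'\rho(u-\omega)\cdot\Phi+\iint\bigl(C|\nabla u||D\Phi|+|F|\bigr).
\end{multline*}
Letting $\vartheta\uparrow1$, we obtain
\[
 \iint p\,w_\tau(x-\ell(t))\lesssim1+\iint|\nabla u|\,w_\tau(x-\ell(t)).
\]
Now integrate with respect to $\nu$ and apply the Cauchy--Schwarz inequality.
\end{proof}

The corresponding estimate for the kinetic energy requires us to discard a small set of times. Let $H(t)=1+\|u(t)\|_{H^1}^2$ on $(0,T)$ and $H=0$ elsewhere. For $\Lambda\ge1$ define
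\begin{gather*}
 \cG=\Bigl\{t\in[0,T]:\int_{t-r}^{t+r}H\le\Lambda r\text{ for all }r>0\Bigr\},\\
 d(t)=\min\{\dist(t,\cG),1/4\}.
\end{gather*}
The Hardy--Littlewood maximal theorem gives $|[0,T]\setminus\cG|\lesssim\Lambda^{-1}$.

\begin{lemma}[Kinetic energy near rays]\label{lem:kinetic}
For a forced compressible flow of size $A$ and every ray $\ell$,
\[
 \iint\rho(1+|u|)^2\,w_{d(t)}(x-\ell(t))\,dx\,dt\le C_\Lambda,
\]
where $C_\Lambda$ depends only on $\Lambda$, $A$, $T$ and the physical parameters.
\end{lemma}

\begin{proof}
For dyadic $r\le1/8$ put
\[
 e_r(t,x)=e^{-|x-\ell(t)|/r},\qquad M_r(t)=\int\rho\,e_r\,dx.
\]
We have $e_r\lesssim r(1+w_r(x-\ell(t)))$ and $\|w_r\|_2^2\lesssim|\log r|$. Lemma~\ref{lem:pressure} with $\nu=\delta_\ell$ therefore gives $\iint\rho^\gamma e_r\lesssim r|\log r|$. Since $\iint e_r\lesssim r^2$, H\"older's inequality yields
\begin{equation}
 \int_0^TM_r\,dt\lesssim r^{1+1/\gamma'}|\log r|.
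 \label{eq:avgmass}
\end{equation}

Split $u=S_Ru+(u-S_Ru)$ with $R=r^{-3\gamma'}$. By \eqref{eq:bernstein}, the first part is $O(|\log r|^{1/2}H^{1/2})$ in $L^\infty$, and the second is $O(r^3H^{1/2})$ in $L^{2\gamma'}$. Hence
\begin{equation}
 \int\rho(1+|u|)^ie_r\,dx\lesssim H^{i/2}\bigl(|\log r|^{i/2}M_r+r^3\bigr),\qquad i=1,2.
 \label{eq:localmoment}
\end{equation}
The continuity equation and the case $i=1$ give
\[
 |M_r'|\le\frac1r\int\rho(1+|u|)e_r\,dx
 \lesssim r^{-1}H^{1/2}\bigl(|\log r|^{1/2}M_r+r^3\bigr).
\]

Divide $[0,T]$ into $\lceil T/r\rceil$ equal intervals, and let $I$ be one that meets $\{d\le r\}$. It lies within distance $2r$ of a point of $\cG$, so $\int_IH\le2\Lambda r$ and $\int_IH^{1/2}\lesssim\Lambda^{1/2}r$. Gronwall's inequality, applied in both directions of time, gives
\[
 \sup_IM_r\lesssim e^{C\sqrt{\Lambda|\log r|}}\Bigl(\frac1r\int_IM_r\,dt+\Lambda^{1/2}r^3\Bigr).
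\]
By \eqref{eq:localmoment} with $i=2$,
\[
 \int_I\!\int\rho(1+|u|)^2e_r\lesssim\Lambda r\Bigl(|\log r|\sup_IM_r+r^3\Bigr).
\]
Sum over these intervals and use \eqref{eq:avgmass}. The logarithmic and exponential factors grow more slowly than any power of $1/r$, so
\[
 \int_{\{d\le r\}}\int_{\{|x-\ell(t)|\le r\}}\rho(1+|u|)^2\,dx\,dt\le C_\Lambda r^{1+1/(2\gamma')}.
\]
Finally, $w_d(z)\lesssim1+\sum_rr^{-1}\one_{\{d\le r\}}\one_{\{|z|\le r\}}$, and the resulting series in $r$ converges.
\end{proof}

Fix a smooth concave function $\Theta:[0,\infty)\to[0,1]$ with $\Theta(0)=0$, $\Theta=1$ on $[1,\infty)$ and $0\le\Theta'\le2$.

\begin{proposition}[Removal of light rays]\label{prop:removal}
Let $F$ be the force of a forced flow of size $A$, compressible or incompressible, and let $\varphi\in C_c^\infty((0,T)\times\Omega;\R^3)$. For every $\Lambda\ge1$, every $\nu$ and every $\tau\in(0,1/4]$,
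\[
 \Bigl|\iint\Theta(\chi_{\nu,\tau})\,F\cdot\varphi\Bigr|
 \le C\Lambda^{-1/2}+C_\Lambda\bigl(\|\nu\|+\|W_{\nu,\tau}\|_{L^2_{t,x}}\bigr).
\]
The constants depend on the flow only through $A$.
\end{proposition}

\begin{proof}
Write $\chi=\chi_{\nu,\tau}$ and $W=W_{\nu,\tau}$.

\smallskip
\noindent\emph{Compressible case.}
Let $\Psi(t,x)=\Theta(\chi_{\nu,\tau+d(t)}(t,x))\varphi(t,x)$. This function is Lipschitz and agrees with $\Theta(\chi)\varphi$ for $t\in\cG$. Therefore
\[
 \Bigl|\iint F\cdot(\Theta(\chi)\varphi-\Psi)\Bigr|\lesssim\|F\|_{L^2_tL^1_x}\,|[0,T]\setminus\cG|^{1/2}\lesssim\Lambda^{-1/2}.
\]
By \eqref{eq:kernels} and $|d'|\le1$,
\[
 |\nabla_{t,x}\Psi|\lesssim W_{\nu,\tau+d(t)}\le\min\{W,\,W_{\nu,d(t)}\}.
\]
Thus \eqref{eq:forced} gives
\[
 \Bigl|\iint F\cdot\Psi\Bigr|\lesssim\iint\rho(1+|u|)^2W_{\nu,d(t)}+\iint(p+|\nabla u|)W.
\]
The first integral is at most $C_\Lambda\|\nu\|$ by Lemma~\ref{lem:kinetic}. The second is controlled by Lemma~\ref{lem:pressure} and the Cauchy--Schwarz inequality.

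\smallskip
\noindent\emph{Incompressible case.}
We correct $\Theta(\chi)\varphi$ to a divergence-free field at a small cost in $L^\infty$. Let $Q(z)=(4\pi)^{-1}\zeta(z)|z|^2\log|z|$. Direct differentiation shows that $\frac12\Delta^2Q=\delta_0+Q_1$ with $Q_1\in C_c^\infty$, and that the $2\times2$ matrix $Q_2=\frac12\Delta Q\,I-\nabla^2Q$ is bounded. For a planar field $f$ put
\[
 \mathcal Pf=(\Delta Q\,I-\nabla^2Q)*\Delta f=f+Q_1*f+Q_2*\Delta f.
\]
Then $\diver\mathcal Pf=0$ and $\|\mathcal Pf-f\|_\infty\lesssim\|f\|_1+\|\Delta f\|_1$. The operator $\mathcal P$ preserves compactness of supports and commutes with derivatives. It is bounded on $L^2$ because $|\xi|^4\widehat Q$ is bounded.

By concavity, $\Delta\Theta(\chi)\le2|\Delta\chi|$. As $\int\Delta\Theta(\chi)\,dx=0$, it follows that $\|\Delta\Theta(\chi)\|_1\le4\|\Delta\chi\|_1\lesssim\|\nu\|$ at each time. Also $\Theta(\chi)+|\nabla_{t,x}\Theta(\chi)|\lesssim W$ and $\|W(t)\|_1\lesssim\|\nu\|$. Let $\Psi$ be obtained by applying $\mathcal P$ to the first two components of $\Theta(\chi)\varphi$ and keeping the third. Then $\Psi$ is an admissible test field, and
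\[
 \|\Psi-\Theta(\chi)\varphi\|_\infty\lesssim\|\nu\|,\qquad
 \|\nabla_{t,x}\Psi\|_{L^2_{t,x}}\lesssim\|W\|_{L^2_{t,x}}.
\]
Ladyzhenskaya's inequality bounds $u$ in $L^4_{t,x}$, so \eqref{eq:forced} gives $|\iint F\cdot\Psi|\lesssim\|W\|_{L^2_{t,x}}$. This proves the claim.
\end{proof}

\section{Compactness for Maxwell--Ohm away from exceptional rays}\label{sec:maxwell}

Throughout this section $(v,X)$ is a Maxwell--Ohm solution of size $A$. For dyadic $N\ge2$ we use the scales and the truncated velocity
\[
 \alpha=N^{-1/16},\qquad h=h_N=N^{-1/32},\qquad v_N=S_{N^{7/8}}v.
\]
Fix a dyadic $N_1\ge4$, put $\tau=1/N_1$, and define
\[
 v^*(t,y)=\max_{2\le N\le N_1}\ \sup_{|z|\le2h_N}|v_N(t,y+z)|.
\]
No constant below depends on $N_1$.

\begin{lemma}[Maximal function]\label{lem:maximal}
For almost every $t$ and every finite measure $\mathfrak m\ge0$ on $\Omega$,
\begin{equation}
 \int v^*(t,y)\,d\mathfrak m(y)\lesssim\|v(t)\|_{H^1}
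 \Bigl(\iint\kappa_\tau(y-y')\,d\mathfrak m(y)\,d\mathfrak m(y')\Bigr)^{1/2}.
 \label{eq:maximal}
\end{equation}
Moreover, uniformly in $(y_0,\omega)\in\Omega\times\Sp$ and $1\le q<\infty$,
\begin{equation}
 \|v^*(t,y_0+s\omega)\|_{L^q(|s|\le T+1)}\lesssim\sqrt q\,\|v(t)\|_{H^1}.
 \label{eq:segment}
\end{equation}
\end{lemma}

\begin{proof}
We suppress $t$. Selecting from a countable dense family, we find Borel functions $N(y)$ and $z(y)$ and unit vectors $e(y)$ such that $|z(y)|\le2h_{N(y)}$ and
\[
 v^*(y)\le2\,e(y)\cdot v_{N(y)}(y+z(y)).
\]
Write $R(y)=N(y)^{7/8}$. By duality between $H^1$ and $H^{-1}$,
\[
 \Bigl(\int v^*d\mathfrak m\Bigr)^2\le4\|v\|_{H^1}^2
 \iint\bigl|G_{y,y'}\bigl(y+z(y)-y'-z(y')\bigr)\bigr|\,d\mathfrak m(y)\,d\mathfrak m(y'),
\]
where $G_{y,y'}$ is the kernel of $S_{R(y)}S_{R(y')}(1-\Delta)^{-1}$. Let $N=\min\{N(y),N(y')\}$. The piece of this kernel at dyadic frequency $M$ is $O((1+M|x|)^{-3})$, and it vanishes for $M>4N^{7/8}$. Summing over $M$ gives
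\[
 |G_{y,y'}(x)|\lesssim\log(e+1/\varrho),\qquad \varrho=|x|+N^{-7/8}.
\]
Take $x=y+z(y)-y'-z(y')$. If $\varrho\le1$, then
\[
 |y-y'|+\tau\le|x|+5N^{-1/32}\le6\varrho^{1/28}.
\]
Hence $\log(e+1/\varrho)\lesssim\kappa_\tau(y-y')$, and this bound is trivial if $\varrho>1$. We have proved \eqref{eq:maximal}.

Next let $J\subset[-T-1,T+1]$ be measurable, and let $\mathfrak m$ be the image of Lebesgue measure on $J$ under $s\mapsto y_0+s\omega$. A disc of radius $r$ has $\mathfrak m$-measure $O(\min\{r,|J|\})$. The double integral in \eqref{eq:maximal} is therefore $O(|J|^2\log(e+1/|J|))$. It follows that the decreasing rearrangement of $s\mapsto v^*(y_0+s\omega)$ is at most $C\|v\|_{H^1}\log^{1/2}(e+1/s)$, which gives \eqref{eq:segment}.
\end{proof}

We now decompose the field. Maxwell's equations read $X_t+i\mathcal A(D)X=-(j,0)$, where $\mathcal A(\xi)(E,B)=(-\xi\times B,\xi\times E)$ is a real symmetric matrix with eigenvalues $0$ and $\pm|\xi|$. Let $\Pi(\xi)$ be the orthogonal projection onto the eigenspace of $|\xi|$. It is real, smooth for $\xi\ne0$ and homogeneous of degree zero, and $\Pi(-\xi)$ projects onto the eigenspace of $-|\xi|$. Put $X_+=\Pi(D)X$, and let $E^\perp$ be the divergence-free part of $E$. Away from the frequency zero,
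\begin{gather}
 (E^\perp,B)=X_++\overline{X_+},\label{eq:real}\\
 (\partial_t+i|D|)X_+=-\Pi(D)(j,0)=-\sigma\Pi(D)(E^\perp+v\times B,0).\label{eq:halfwave}
\end{gather}
The Strichartz estimate~\cite{Strichartz} states that
\[
 \|e^{-it|D|}P_Nf\|_{L^6((0,T)\times\R^2)}\lesssim N^{1/2}\|f\|_2.
\]
It holds on $\T^2$ as well, by finite speed of propagation. Since $j$ is bounded in $L^1_tL^2_x$, Duhamel's formula and summation over dyadic frequencies give
\begin{equation}
 \|S_RB\|_{L^6_{t,x}}\lesssim R^{1/2},\qquad R\ge1.
 \label{eq:strichartz}
\end{equation}

Fix $N\ge2$. Take an even real $\phi\in C_c^\infty(-1,1)$ and a real $g_0\in C_c^\infty(\{|z|<1/4\})$, both of unit $L^2$ norm. With $\angle(\xi,\omega)$ the signed angle, set
\[
 m_\omega(\xi)=\alpha^{-1/2}\phi\bigl(\angle(\xi,\omega)/\alpha\bigr)\psi_N(\xi),\qquad g(z)=h^{-1}g_0(z/h).
\]
Then $\int_{\Sp}m_\omega^2\,d\omega=\psi_N^2$ and $m_{-\omega}(\xi)=m_\omega(-\xi)$. The transform
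\[
 (\cT Y)(y,\omega;x)=g(x-y)\,m_\omega(D)Y(x)
\]
maps $L^2(\Omega)$ into $L^2(dy\,d\omega\,dx)$, and $\cT^*\cT=P_N$. Define
\begin{gather*}
 Z=\cT X_+,\qquad f(t,y,\omega)=\|Z(t,y,\omega;\cdot)\|_{L^2_x},\\
 V(t,y)=\sigma\Bigl(1+\sup_{|z|\le h}|v_N(t,y+z)|\Bigr).
\end{gather*}
Thus $\|f(t)\|_{L^2_{y,\omega}}=\|\psi_N(D)X_+(t)\|_2$. We write $\check f(t,y,\omega)=f(t,y,-\omega)$, and use the same notation for other functions of $(t,y,\omega)$.

\begin{lemma}[Transport inequality]\label{lem:transport}
There is a function $r\ge0$ with $\|r\|_{L^1_tL^2_{y,\omega}}\lesssim N^{-1/32}$ such that
\begin{equation}
 f(t,y+t\omega,\omega)\le f(0,y,\omega)+\int_0^t\bigl[V(f+\check f)+r\bigr](s,y+s\omega,\omega)\,ds.
 \label{eq:transport}
\end{equation}
\end{lemma}

\begin{proof}
The support of $m_\omega$ lies in a convex sector on which $|\xi|-\omega\cdot\xi$ has gradient of length at most $\alpha$. Extend this function from the support to a bounded real function $q_\omega$ on $\R^2$ with Lipschitz constant $\alpha$, choosing the $q_\omega$ to be rotations of one another. Let $Y_\omega=m_\omega(D)X_+$. Since $(\nabla_x+\nabla_y)g(x-y)=0$, equation \eqref{eq:halfwave} gives
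\begin{equation}
 \bigl(\partial_t+\omega\cdot\nabla_y+\omega\cdot\nabla_x+iq_\omega(D_x)\bigr)Z=G+R_1+R_2+R_3+R_4,
 \label{eq:Z}
\end{equation}
where, with $g$ standing for $g(x-y)$,
\begin{align*}
 G&=-\sigma g\,\Pi(\omega)\bigl(m_\omega(D)E^\perp+v_N\times m_\omega(D)B,\,0\bigr),\\
 R_1&=i\,[q_\omega(D_x),g]\,Y_\omega,\\
 R_2&=-\sigma g\,m_\omega(D)\bigl(\Pi(D)-\Pi(\omega)\bigr)(E^\perp+v\times B,0),\\
 R_3&=-\sigma g\,\Pi(\omega)\bigl(m_\omega(D)(v_N\times B)-v_N\times m_\omega(D)B,\,0\bigr),\\
 R_4&=-\sigma g\,\Pi(\omega)\bigl(m_\omega(D)((v-v_N)\times B),\,0\bigr).
\end{align*}
By \eqref{eq:real}, $m_\omega(D)(E^\perp,B)=Y_\omega+\overline{Y_{-\omega}}$. Hence $\|G\|_{L^2_x}\le V(f+\check f)$.

We estimate the remainders in $L^2(dy\,d\omega\,dx)$, whose norm we denote by $\|\cdot\|$. Plancherel's theorem in $x$ and $y$ gives
\[
 \|R_1\|\le\alpha\|\nabla g\|_2\|X\|_2\lesssim\alpha/h=N^{-1/32}.
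\]
On the support of $m_\omega$ we have $|\Pi(\xi)-\Pi(\omega)|\lesssim\alpha$, so
\[
 \|R_2\|\lesssim N^{-1/16}(\|E\|_2+\|j\|_2).
\]
The map $\xi\mapsto m_\cdot(\xi)\in L^2(\Sp)$ has Lipschitz constant $O((\alpha N)^{-1})$. Young's inequality on the Fourier side then gives
\[
 \|R_3\|\lesssim(\alpha N)^{-1}\|\widehat{\nabla v_N}\|_{1}\|B\|_2
 \lesssim(\alpha N)^{-1}N^{7/8}\|v\|_{H^1}=N^{-1/16}\|v\|_{H^1}.
\]
Finally, $\psi_N(D)(P_Mv\times B)=\psi_N(D)(P_Mv\times S_{4\max(M,N)}B)$. By \eqref{eq:bernstein} and \eqref{eq:strichartz},
\begin{align*}
 \int_0^T\|R_4\|\,dt&\lesssim\sum_{M>N^{7/8}}\|P_Mv\|_{L^2_tL^3_x}\|S_{4\max(M,N)}B\|_{L^6_{t,x}}\\
 &\lesssim\sum_{M>N^{7/8}}M^{-2/3}\max(M,N)^{1/2}\lesssim N^{-1/12}.
\end{align*}
Put $r=\sum_i\|R_i\|_{L^2_x}$. The operator $\omega\cdot\nabla_x+iq_\omega(D_x)$ generates a unitary group on $L^2_x$. Duhamel's formula for $t\mapsto Z(t,y+t\omega,\omega;\cdot)$ in \eqref{eq:Z} therefore gives \eqref{eq:transport}.
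\end{proof}

The term $\check f$ in \eqref{eq:transport} accounts for reflected waves. The next lemma shows that, up to a bounded factor in $L^2$, a wave is amplified only along its own ray. Let
\[
 U(t,y,\omega)=\int_0^tV(s,y-(t-s)\omega)\,ds.
\]

\begin{lemma}[Control of reflected waves]\label{lem:reflection}
For $2\le N\le N_1$ and $0\le t\le T$,
\[
 \|e^{-U}f(t)\|_{L^2_{y,\omega}}\lesssim\|\psi_N(D)X_0\|_2+N^{-1/32}.
\]
\end{lemma}

\begin{proof}
Put $b=e^{-U}f$ and $\Gamma=Ve^{\check U}$. Gronwall's inequality along each ray turns \eqref{eq:transport} into
\[
 b(t,y+t\omega,\omega)\le b(0,y,\omega)+\int_0^t[\Gamma\check b+r](s,y+s\omega,\omega)\,ds.
\]
Fix $(y_0,\omega)$. On the trapezoid $\mathcal Q=\{0\le t\le T,\ |s|\le T+1-t\}$ let $b_\pm(t,s)=b(t,y_0+s\omega,\pm\omega)$, and define $\Gamma_\pm$ and $r_\pm$ in the same way. Extend these functions by zero outside $\mathcal Q$. Backward characteristics that start in $\mathcal Q$ stay in $\mathcal Q$, so for all $s\in\R$,
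\[
 b_\pm(t,s\pm t)\le e_\pm(t,s):=b_\pm(0,s)+\int_0^t[\Gamma_\pm b_\mp+r_\pm](t',s\pm t')\,dt'.
\]

Since $V\le\sigma(1+v^*)$, estimate \eqref{eq:segment} and Minkowski's inequality show that $s\mapsto U(t,y_0+s\omega,\pm\omega)$ has $L^q$ norm $O(\sqrt q)$ on each time section of $\mathcal Q$. Expanding the exponential in its power series, we see that $e^U$ is bounded in $L^4$ on these sections. Also $V$ is bounded in $L^2_tL^4_s(\mathcal Q)$. Consequently
\[
 \|\Gamma_+\|_{L^2(\mathcal Q)}+\|\Gamma_-\|_{L^2(\mathcal Q)}\lesssim1,
\]
uniformly in $y_0$, $\omega$ and $N$.

The functions $e_\pm$ are nondecreasing in $t$. For almost every $(y_0,\omega)$ they belong to $L^2_s$, because $f$ is bounded for fixed $N$. If $t\le t_2$, then $b_-(t,s+t)\le e_-(t_2,s+2t)$. For $t_1<t_2$ the Cauchy--Schwarz inequality therefore gives
\[
 \int_{t_1}^{t_2}[\Gamma_+b_-](t,s+t)\,dt
 \le\Bigl(\int_{t_1}^{t_2}\Gamma_+(t,s+t)^2dt\Bigr)^{1/2}\|e_-(t_2)\|_{L^2_s}.
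\]
Taking the $L^2$ norm in $s$, we get
\[
 \|e_+(t_2)\|_2\le\|e_+(t_1)\|_2+\|\Gamma_+\|_{L^2((t_1,t_2)\times\R)}\|e_-(t_2)\|_2+\|r_+\|_{L^1_tL^2_s},
\]
and the same holds with the signs exchanged. Divide $[0,T]$ into $O(1)$ intervals on which both norms of $\Gamma_\pm$ are at most $1/2$. Adding the two inequalities, absorbing and iterating, we obtain
\[
 \|b_+(t)\|_{L^2(|s|\le1)}\lesssim\sum_\pm\bigl(\|b_\pm(0)\|_{L^2_s}+\|r_\pm\|_{L^1_tL^2_s}\bigr).
\]
Now take the $L^2$ norm in $(y_0,\omega)$. Translation invariance and Minkowski's inequality give $\|b(t)\|_{L^2_{y,\omega}}\lesssim\|f(0)\|_{L^2_{y,\omega}}+\|r\|_{L^1_tL^2_{y,\omega}}$, as required.
\end{proof}

The exceptional rays are the elements of
\[
 \cB=\Bigl\{\ell:\int_0^Tv^*(t,\ell(t))\,dt\ge L\Bigr\}.
\]
By dominated convergence, the integral is a continuous function of $\ell$, and it vanishes at infinity when $\Omega=\R^2$. Thus $\cB$ is compact.

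\begin{lemma}[Capacity of the exceptional rays]\label{lem:capacity}
There is $L_0$, depending only on $A$ and $T$, such that for $L\ge L_0$ some measure $\nu\ge0$ on $\cB$ satisfies \eqref{eq:small} and
\[
 \chi_{\nu,\tau}(t,\ell(t))\ge1\qquad\text{for all }\ell\in\cB,\ t\in[0,T].
\]
\end{lemma}

\begin{proof}
Let $\cK(\ell,\ell')=\int_0^T\kappa_\tau(\ell(s)-\ell'(s))\,ds$. We first show that, for every $t\in[0,T]$,
\begin{equation}
 \cK(\ell,\ell')\le C_1\bigl(1+k_\tau(\ell(t)-\ell'(t))\bigr).
 \label{eq:kaufman}
\end{equation}
Put $z(s)=\ell(s)-\ell'(s)$ and $\varrho=|z(t)|$. We may assume $\varrho>0$, since $\kappa_\tau$ is largest at the origin. In the plane, $z$ is affine. If $|z(s)|\le\delta\varrho$ for some $s\in[0,T]$ and some $\delta\le1/2$, then $|z'|\ge\varrho/(2T)$. Hence
\[
 |\{s\in[0,T]:|z(s)|\le\delta\varrho\}|\le4T\delta.
\]
On the torus the same bound holds up to a constant. Indeed, only $O(1)$ lifts of $z$ come within distance one of the origin, and each has length at least $\varrho$ at time $t$. Since
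\[
 \kappa_\tau(z(s))\le\kappa_\tau(z(t))+\log_+(\varrho/|z(s)|),
\]
integration in $s$ and \eqref{eq:kernels} prove \eqref{eq:kaufman}.

If $\cB$ is empty, take $\nu=0$. Otherwise, as $\cK$ is continuous, some probability measure $\nu_0$ on $\cB$ minimizes $I=\iint\cK\,d\nu_0\,d\nu_0$. Comparison with $(1-s)\nu_0+s\delta_\ell$ as $s\downarrow0$ gives
\[
 \int\cK(\ell,\ell')\,d\nu_0(\ell')\ge I\qquad\text{for every }\ell\in\cB.
\]
Applying \eqref{eq:maximal} to the image of $\nu_0$ under $\ell\mapsto\ell(t)$, we find
\[
 L\le\int_0^T\!\!\int v^*(t,\ell(t))\,d\nu_0(\ell)\,dt\lesssim I^{1/2}.
\]
In particular $I\ge2C_1$ if $L_0$ is large. By \eqref{eq:kaufman},
\[
 \chi_{\nu_0,\tau}(t,\ell(t))\ge I/C_1-1\ge I/(2C_1)\qquad(\ell\in\cB).
\]
The measure $\nu=(2C_1/I)\nu_0$ therefore has the required potential. Its mass is $2C_1/I$, and \eqref{eq:kernels} gives $\|W_{\nu,\tau}\|^2_{L^2_{t,x}}\lesssim\iint\cK\,d\nu\,d\nu=4C_1^2/I$. This is \eqref{eq:small}.
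\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:maxwell}]
For (i), take the $L^2_{y,\omega}$ norm in \eqref{eq:transport}. By \eqref{eq:bernstein}, $\|V\|_{L^1_tL^\infty_y}\lesssim\sqrt{\log N}$, so Gronwall's inequality and \eqref{eq:real} give the result.

For (ii), use $B\in C([0,T];L^2)$ to choose $N_1\ge4N_0$ such that
\[
 \|B-S_{N_1}B\|_{L^\infty_tL^2_x}\le N_0^{-1}.
\]
Let $\nu$ be given by Lemma~\ref{lem:capacity}. Fix $t$ and put $O=\{x:\chi_{\nu,\tau}(t,x)<1\}$. For $N_0<N\le N_1$, let $\Sigma_N$ be the set of $(y,\omega)$ where $U(t,y,\omega)<\sigma(T+L)$. With $\cT$, $Z$ and $U$ taken at frequency $N$, write
\[
 P_NX_+(t)=\cT^*(\one_{\Sigma_N}Z)+\cT^*(\one_{\Sigma_N^c}Z)=:Y_N'+Y_N''.
\]

\smallskip
\noindent\emph{Step 1: the ordinary packets.}
Lemma~\ref{lem:reflection} gives
\[
 \|Y_N'\|_2\le\|\one_{\Sigma_N}f(t)\|_{L^2_{y,\omega}}\lesssim e^{\sigma L}\bigl(\|\psi_N(D)X_0\|_2+N^{-1/32}\bigr).
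\]
The Fourier transform of $Y_N'$ is supported in $N/2\le|\xi|\le2N$. By almost orthogonality, $\|\sum_NY_N'\|_2$ is bounded by the right-hand side of \eqref{eq:quasi}.

\smallskip
\noindent\emph{Step 2: the exceptional packets.}
If $(y,\omega)\notin\Sigma_N$, then
\[
 \int_0^t\sup_{|z|\le h}|v_N(s,y-(t-s)\omega+z)|\,ds\ge L.
\]
The definition of $v^*$ uses the radius $2h$. Hence, whenever $|x-y|\le h$, the ray with direction $\omega$ that passes through $x$ at time $t$ belongs to $\cB$. By Lemma~\ref{lem:capacity}, no such $x$ lies in $O$. Now
\begin{gather*}
 Y_N''=\int_{\Sp}m_\omega(D)F_\omega\,d\omega,\\
 F_\omega(x)=\int g(x-y)\one_{\Sigma_N^c}(y,\omega)Z(t,y,\omega;x)\,dy.
\end{gather*}
The function $F_\omega$ vanishes within distance $h/2$ of $O$, and $\int\|F_\omega\|_2^2\,d\omega\le\|X(t)\|_2^2$. Four integrations by parts bound the kernel of $m_\omega(D)$ on $\R^2$ by $C\alpha^{-1/2}N^2(\alpha N|x|)^{-4}$. Since $\alpha Nh=N^{29/32}$, its $L^1$ norm on $\{|x|\ge h/2\}$ is $O(N^{-1})$, and the same holds after periodization. Thus $\|Y_N''\|_{L^2(O)}\lesssim N^{-1}$.

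Summing over $N$ and using \eqref{eq:real} and the choice of $N_1$, we obtain \eqref{eq:quasi}.
\end{proof}

\section{The global finite-energy construction}\label{sec:construction}

\subsection{Closure of the Lorentz force}

The following proposition is used in every limit. Case (a) serves for the inner approximations, and case (b) for the final one.

\begin{proposition}[Electromagnetic closure]\label{prop:closure}
Let $(u_n,X_n)$ be Maxwell--Ohm solutions of size $A$ with $X_n(0)\to X_0$ in $L^2$. Along a subsequence,
\[
 u_n\weak u\text{ in }L^2_tH^1_x,\qquad j_n\weak j\text{ in }L^2_{t,x},\qquad X_n\to X\text{ in }C_w([0,T];L^2),
\]
and $(u,X)$ is a Maxwell--Ohm solution with current $j$ and initial value $X_0$. Moreover, $j_n\times B_n\to j\times B$ in $\D'$ if one of the following holds:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
\item $X_n(0)$ is bounded in $H^1$;
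\item $u_n$ and $j_n\times B_n$ are the velocity and force of a forced flow, compressible or incompressible, whose size is bounded independently of $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
The derivatives $\partial_tX_n$ are bounded in $L^2_tH^{-1}_x$. This gives the stated convergences, and also $B_n\to B$ in $C([0,T];H^{-1}_{\rm loc})$. Hence $u_n\times B_n\to u\times B$ in $\D'$, and Ohm's law passes to the limit. The limit $X$ solves the linear Maxwell equations with source $j\in L^2_{t,x}$, so it is given by Duhamel's formula and is continuous in $L^2$.

In case (a), Theorem~\ref{thm:maxwell}(i) bounds $B_n$ in $L^\infty_tH^{1/64}_x$. Thus $B_n\to B$ in $C([0,T];L^2_{\rm loc})$, and the product converges.

In case (b), fix a test field $\varphi$, numbers $\Lambda,R\ge1$ and $L\ge L_0$, and a dyadic $N_0$. Let $\nu_n,\tau_n$ be given by Theorem~\ref{thm:maxwell}(ii), and put $\theta_n=\Theta(\chi_{\nu_n,\tau_n})$. Then
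\begin{align*}
 j_n\times B_n-j\times B={}&\theta_n\,j_n\times B_n-\theta_n\,j_n\times B\\
 &+(1-\theta_n)\,j_n\times(B_n-B)+(j_n-j)\times B.
\end{align*}
We pair each term with $\varphi$.

By Proposition~\ref{prop:removal} and \eqref{eq:small}, the first term contributes at most $C\Lambda^{-1/2}+C_\Lambda L^{-1}$. Since $\|\theta_n\|_{L^2_{t,x}}\lesssim L^{-1}$, the second contributes at most
\[
 C\|\theta_nB\|_{L^2_{t,x}}\lesssim RL^{-1}+\|B\one_{\{|B|>R\}}\|_{L^2_{t,x}}.
\]
The fourth tends to zero by weak convergence. In the third, write
\[
 B_n-B=(B_n-S_{N_0}B_n)+S_{N_0}(B_n-B)+(S_{N_0}B-B).
\]
The middle part tends to zero pointwise and boundedly. The factor $1-\theta_n$ vanishes where $\chi_{\nu_n,\tau_n}\ge1$, so \eqref{eq:quasi} applies to the first part. Altogether,
\begin{multline*}
 \limsup_{n\to\infty}\Bigl|\iint(j_n\times B_n-j\times B)\cdot\varphi\Bigr|
 \lesssim\Lambda^{-1/2}+\frac{C_\Lambda+R}{L}+\|B\one_{\{|B|>R\}}\|_{L^2_{t,x}}\\
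 +e^{\sigma L}\bigl(\|\one_{\{|D|\ge N_0\}}X_0\|_2+N_0^{-1/32}\bigr)+\|B-S_{N_0}B\|_{L^2_{t,x}}.
\end{multline*}
Let $N_0\to\infty$, then $L\to\infty$, and finally $\Lambda,R\to\infty$.
\end{proof}

In the compressible limits the force is also paired with test functions that depend on the density. For this we use the following observation, whose one-dimensional version appears in \cite{Yu1}. Suppose that $F_n$ is bounded in $L^2_tL^1_x$, that $F_n\to F\in L^2_tL^1_x$ in $\D'$, and that $b_n\to b$ in $C_w([0,T];L^q(\T^2))$ for some $q>2$. Put $\mathcal Rb=\nabla\Delta^{-1}(b-\langle b\rangle)$. The operator $\mathcal R:L^q\to C(\T^2)$ is compact, so $\mathcal Rb_n\to\mathcal Rb$ uniformly. Therefore
\begin{equation}
 \iint\phi\,F_n\cdot\mathcal Rb_n\longrightarrow\iint\phi\,F\cdot\mathcal Rb
 \qquad\text{for }\phi\in C_c^\infty((0,T)\times\T^2).
 \label{eq:moving}
\end{equation}

\subsection{Approximation, the Galerkin limit, and removal of the density viscosity}\label{sub:approx}

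Fix $\beta>\max\{4,\gamma\}$ and $\eta>0$, and let $p_\eta(\rho)=a\rho^\gamma+\eta\rho^\beta$. Take smooth data on $\T^2$ with positive density and divergence-free magnetic field. For $\delta>0$ we consider
\begin{gather*}
 \rho_t+\diver(\rho u)=\delta\Delta\rho,\\
\begin{split}
 (\rho u)_t+\diver(\rho u\otimes u)&+\nabla p_\eta(\rho)+\delta(\nabla\rho\cdot\nabla)u\\
 &-\mu\Delta u-(\mu+\lambda)\nabla\diver u=j\times B,
\end{split}
\end{gather*}
together with \eqref{eq:maxwell}--\eqref{eq:ohm}. At the Galerkin level, $u$ is a trigonometric polynomial of degree at most $K$, and only the momentum equation is projected.

For such a velocity, continuous in time, the Maxwell--Ohm system is a bounded perturbation of a unitary group on $L^2$. Its solution $X\in C_tL^2_x$, and hence the force $j\times B\in C_tL^1_x$, is a locally Lipschitz function of $u$ by Gronwall's inequality. The contraction argument of \cite[Section~2]{FNP} thus gives a local solution. Testing the momentum equation with $u$ and adding the electromagnetic energy balance, we find
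\begin{multline}
 \frac d{dt}\Bigl(\mathcal E+\frac\eta{\beta-1}\int\rho^\beta\Bigr)
 +\int\Bigl(\mu|\nabla u|^2+(\mu+\lambda)(\diver u)^2+\frac{|j|^2}\sigma\Bigr)\\
 +\delta\int\frac{p_\eta'(\rho)}\rho|\nabla\rho|^2=0.
 \label{eq:approx-energy}
\end{multline}
By \eqref{eq:poincare} and the maximum principle for $\rho$, the solution is global. Moreover, $(u,X)$ is a Maxwell--Ohm solution whose size is bounded independently of $K$ and $\delta$, and $j\times B$ is bounded in $L^2_tL^1_x$.

We let $K\to\infty$ and then $\delta\to0$. Without a force, it is proved in \cite[Sections~2--3]{FNP} that subsequences converge to a renormalized solution of the compressible Navier--Stokes equations with pressure $p_\eta$, which satisfies the energy inequality. See \cite[Chapter~7]{Feireisl} for arbitrary dimension; on the torus $\mathcal R$ replaces the Bogovski\u\i{} operator. Beyond the energy balance, a force enters that proof in three places.
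\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2.2em]
\item It enters the time equicontinuity of $\int\rho u\cdot\varphi\,dx$ for smooth $\varphi$. The bound in $L^2_tL^1_x$ suffices for this.
\item It enters the pressure estimate, through the test function $\mathcal R\rho$. This function is uniformly bounded, because $\rho$ is bounded in $L^\infty_tL^\beta_x$ and $\beta>2$.
\item It enters the limits in the momentum equation and in the effective-flux identity. The initial fields are fixed and smooth, so Proposition~\ref{prop:closure}(a) identifies the limit of $j\times B$. Then \eqref{eq:moving}, with $b_n$ equal to the density, handles the flux identity.
\end{enumerate}
Proposition~\ref{prop:closure} also passes \eqref{eq:maxwell}--\eqref{eq:ohm} to both limits. We obtain a global weak solution $(\rho_\eta,u_\eta,X_\eta)$ with pressure $p_\eta$. It satisfies \eqref{eq:renorm}, and it satisfies \eqref{eq:energy} with $\frac\eta{\beta-1}\int\rho^\beta$ added to the energy.

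\subsection{Removal of the artificial pressure}

We treat this limit together with the stability assertion, which corresponds to $\eta_n=0$ below.

\begin{proposition}[Fluid compactness with an integrable force]\label{prop:fluid}
Let $0\le\eta_n\to0$. Let $(\rho_n,u_n,p_{\eta_n}(\rho_n),F_n)$ be forced compressible flows of size $A$ that satisfy \eqref{eq:renorm}. Assume that $\rho_n(0)\to\rho_0$ in $L^\gamma$, $(\rho_nu_n)(0)\weak m_0$ in $L^{p_0}$, and $F_n\to F\in L^2_tL^1_x$ in $\D'$. Then, along a subsequence, $\rho_n\to\rho$ in $L^1_{t,x}$ and $u_n\weak u$ in $L^2_tH^1_x$. The limit $(\rho,u,a\rho^\gamma,F)$ is a forced compressible flow that satisfies \eqref{eq:renorm} and has the data $(\rho_0,m_0)$.
\end{proposition}

\begin{proof}
We follow \cite[Section~4]{FNP} and \cite[Chapters~5--6]{Feireisl}, keeping track of the force.

\smallskip
\noindent\emph{Step 1: the pressure estimate.}
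Choose $\theta\in(0,1)$ so that $q=\gamma/\theta>\max\{2,\gamma'\}$. Let $b_n=(1+\rho_n)^\theta$, which is bounded in $L^\infty_tL^q_x$. Then $\mathcal Rb_n$ is bounded in $L^\infty_tW^{1,q}_x\subset L^\infty_{t,x}$. By \eqref{eq:renorm}, $\partial_t\mathcal Rb_n$ is bounded in $L^2_tL^{q_1}_x$ for every $q_1<q$. For every $1\le s<\gamma$, the momentum $\rho_nu_n$ is bounded in $L^2_tL^s_x$ and $\rho_n|u_n|^2$ is bounded in $L^1_tL^s_x$.

Use $\mathcal Rb_n$, multiplied by a time cutoff, in \eqref{eq:forced}. This is justified by first truncating the function $(1+\rho)^\theta$ and mollifying. The bounds just listed control all terms other than the pressure. In particular, the force term is at most $\|F_n\|_{L^1_{t,x}}\|\mathcal Rb_n\|_\infty$. We conclude that
\[
 \iint\bigl(a\rho_n^{\gamma+\theta}+\eta_n\rho_n^{\beta+\theta}\bigr)\le C.
\]
Thus $\eta_n\rho_n^\beta\to0$ in $L^{1+\theta/\beta}_{t,x}$, and $\rho_n^\gamma$ is bounded in $L^{1+\theta/\gamma}_{t,x}$.

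\smallskip
\noindent\emph{Step 2: the weak limit.}
The time derivatives of $\rho_n$ and $\rho_nu_n$ are bounded in $L^2_tH^{-3}_x$. In two dimensions, $L^\gamma$ and $L^{p_0}$ embed compactly in $H^{-1}$. After extraction,
\begin{gather*}
 \rho_n\to\rho\text{ in }C_w([0,T];L^\gamma),\qquad
 \rho_nu_n\to\rho u\text{ in }C_w([0,T];L^{p_0}),\\
 \rho_nu_n\otimes u_n\to\rho u\otimes u\text{ in }\D'.
\end{gather*}
Denote weak limits by bars. The limit solves \eqref{eq:mass} and \eqref{eq:forced} with force $F$ and pressure $a\overline{\rho^\gamma}$.

\smallskip
\noindent\emph{Step 3: the effective flux.}
Let $T_k(z)=kT_1(z/k)$, where $T_1$ is smooth and concave, $T_1(z)=z$ for $z\le1$, and $T_1(z)=2$ for $z\ge3$. By \eqref{eq:renorm}, $T_k(\rho_n)\to\overline{T_k(\rho)}$ in $C_w([0,T];L^s)$ for every finite $s>1$. For a scalar test function $\phi$, test the $n$th momentum equation with $\phi\,\mathcal RT_k(\rho_n)$ and the limiting one with $\phi\,\mathcal R\overline{T_k(\rho)}$. The force terms converge by \eqref{eq:moving}. The other terms are those of the cited references, where they are handled by the div--curl lemma using only the convergences already obtained. The result is
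\[
 a\Bigl(\overline{\rho^\gamma T_k(\rho)}-\overline{\rho^\gamma}\;\overline{T_k(\rho)}\Bigr)
 =(2\mu+\lambda)\Bigl(\overline{T_k(\rho)\diver u}-\overline{T_k(\rho)}\diver u\Bigr).
\]

\smallskip
\noindent\emph{Step 4: strong convergence.}
The rest of the argument does not involve the momentum equation, and we quote it from \cite[Section~4]{FNP} and \cite[Chapter~6]{Feireisl}. For renormalized solutions of \eqref{eq:mass} with the above bounds, the identity of Step~3 implies
\[
 \sup_k\limsup_{n\to\infty}\|T_k(\rho_n)-T_k(\rho)\|_{L^{\gamma+1}_{t,x}}<\infty.
\]
Since $\gamma+1>2$, the limit is then renormalized. If in addition the initial densities converge strongly, then $\rho_n\to\rho$ in $L^1_{t,x}$. Hence $\overline{\rho^\gamma}=\rho^\gamma$.
\end{proof}

\subsection{Initial data and completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $J_s$ be convolution with a nonnegative mollifier at scale $s$. Put
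\[
 \rho_{0,\eta}=J_s\rho_0+s,\qquad
 m_{0,\eta}=\sqrt{\rho_{0,\eta}}\,J_s\bigl(m_0/\sqrt{\rho_0}\bigr),\qquad
 X_{0,\eta}=J_sX_0,
\]
where $s=s(\eta)\to0$ so slowly that $\eta\int\rho_{0,\eta}^\beta\to0$. These data converge to $(\rho_0,m_0,X_0)$ in $L^\gamma\times L^{p_0}\times L^2$, and their augmented energies converge to $\mathcal E_0$.

Take the solutions of Section~\ref{sub:approx} with these data. By the energy inequality and \eqref{eq:poincare}, on each $(0,T)$ the pairs $(u_\eta,X_\eta)$ are Maxwell--Ohm solutions of bounded size. Likewise, $(\rho_\eta,u_\eta,p_\eta(\rho_\eta),j_\eta\times B_\eta)$ are forced compressible flows of bounded size. Proposition~\ref{prop:closure}(b) gives a subsequence whose limit satisfies \eqref{eq:maxwell}--\eqref{eq:ohm}, with $j_\eta\times B_\eta\to j\times B$ in $\D'$. Proposition~\ref{prop:fluid} then gives \eqref{eq:mass}, \eqref{eq:mom} and \eqref{eq:renorm}. Inequality \eqref{eq:energy} follows by weak lower semicontinuity, after integration against a nonnegative function of time. A diagonal argument in $T$ yields a global solution.

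The same two propositions, with $\eta_n=0$, prove the stability assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inc}]
Suppose first that $X_0\in H^1$. Let $\mathbb P_K$ be the orthogonal projection onto divergence-free fields with frequencies $|\xi|\le K$. We solve
\[
 u_t=\mathbb P_K\bigl(\mu\Delta u-\diver(u\otimes u)+j\times B\bigr),\qquad u(0)=\mathbb P_Ku_0,
\]
coupled to \eqref{eq:maxwell}--\eqref{eq:ohm} in Duhamel form. The projection maps $L^1$ and $L^2$ boundedly into $L^2\cap L^\infty$. The system is therefore locally Lipschitz in $\mathbb P_KL^2\times L^2$, and the energy identity makes its solution $(u_K,X_K)$ global.

The derivatives $\partial_tu_K$ are bounded in $L^2_tH^{-3}_x$. By the Aubin--Lions lemma, a subsequence of $u_K$ converges in $L^2_tL^2_{\rm loc}$ and in $C_w([0,T];L^2)$. Proposition~\ref{prop:closure}(a) identifies the Lorentz force. Since $\mathbb P_K\Psi\to\Psi$ in $H^3$ for every divergence-free test field, the limit is a finite-energy weak solution.

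Now consider any sequence of finite-energy weak solutions whose data converge in $L^2$. The pairs $(u_n,j_n\times B_n)$ are forced incompressible flows of bounded size, so Proposition~\ref{prop:closure}(b) applies. The Aubin--Lions lemma handles the convective term as before, and the energy inequality passes to the limit by lower semicontinuity. This proves stability. Applying it to the data $(u_0,J_{1/n}X_0)$, with a diagonal argument in $T$, proves existence.
\end{proof}

\end{document}
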